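\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}

\title[Extremality of the quasiradial $2$-solution]{Extremality of the quasiradial $2$-solution to the $p$-Laplace equation in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k(p)$ be the degree of the planar quasiradial $2$-solution to the $p$-Laplace equation. We prove that, in every dimension, a $p$-harmonic function which vanishes on the boundary of a half-space and grows more slowly than $|x|^{k(p)}$ is linear. The same exponent gives the optimal regularity at a flat boundary and a sharp two-phase inequality of Alt--Caffarelli--Friedman type. These results hold for $7/4\le p\le 7$ and for all $p$ larger than an absolute constant. For the remaining $p>7$ we obtain them with an explicit exponent greater than Aronsson's $4/3$.
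\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the slowest possible growth of nonlinear solutions to
\begin{equation}\label{main}
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,
\end{equation}
in $\R^n$. For $n=2$ the model solutions are the quasiradial ones, $\rho^kf(\theta)$, of Krol' \cite{Kr} and Aronsson \cite{Ar}. Tkachev \cite{Tk} calls the one with $2N$ nodal sectors the $N$-solution, and found its algebraic parametrization. The $1$-solutions are linear, and the $2$-solution has degree
\begin{equation}\label{k}
k(p)=1+\al(p),\qquad \al(p)=\frac{p+\sqrt{p^2+12p-12}}{6(p-1)}.
\end{equation}
Iwaniec and Manfredi \cite{IM} proved that $k(p)$ is the optimal order of regularity in the plane.

Whether the $2$-solution remains extremal for $n\ge3$, where the hodograph method is not available, is a basic question of the theory. Oh \cite{Oh} proved by perturbation that it does for $2<p<2+d_0(n)$, with $d_0(n)$ small. For general $p>2$, Lee and Oh \cite{LO} obtained, with computer assistance, a gradient H\"older exponent slightly above $1/(p-1)$; they also record the conjecture that the optimal exponent is never below $1/3$. Nystr\"om \cite{Ny} found a non-explicit exponent depending only on $n$. For $p<2$ close to $2$ the planar bound is false at interior points, by examples of Kauranen and Siltakoski \cite{KS}. Regularity estimates yield Liouville theorems (see \cite{KSZ}), and by reflection they apply at a flat boundary. For $n\ge3$ and $p\ne2$ we know of no better boundary exponents than those obtained in this way.

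Our aim is to answer the question at a flat boundary, for $p$ far from $2$ and in all dimensions at once. Put
\[
\mathcal P=[7/4,\,7]\cup[p_0,\infty),
\]
where $p_0$ is the absolute constant of Proposition~\ref{large}. Let $H=\{x_n>0\}$ and $B_\rho^+=B_\rho\cap H$. The main result, Theorem~\ref{twophase}, is the following inequality for $p\in\mathcal P$. If $u_1,u_2\ge0$ are $p$-subharmonic in $B_1^+$, vanish on $\partial H$, and $u_1u_2\equiv0$, then
\begin{equation}\label{key}
\sup_{B_\rho^+}u_1\cdot\sup_{B_\rho^+}u_2\le C\rho^{2k(p)}\sup_{B_1^+}u_1\cdot\sup_{B_1^+}u_2,\qquad 0<\rho<1.
\end{equation}
For $p=2$ this follows from \cite{FH}, \cite{ACF}, because $u_i/x_n$ is subharmonic in $\R^{n+2}$.

Two consequences concern solutions of \eqref{main} which vanish on $\partial H$. Such a solution in all of $H$ is a multiple of $x_n$ as soon as it is $o(|x|^{k(p)})$ (Theorem~\ref{liouville}). A local solution satisfies, when $p\ge2$,
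\[
|u(x)-\partial_nu(0)\,x_n|\le C|x|^{k(p)}\sup|u|,
\]
so its normal derivative has exactly the H\"older exponent of Iwaniec and Manfredi (Theorem~\ref{regularity}). The $2$-solution shows that all these statements are sharp. In particular, for $p$ slightly below $2$ the planar bound holds at the boundary although it fails in the interior. For $7<p<p_0$ we do not reach the sharp exponent, but we obtain one greater than $4/3$. Thus the $1/3$ conjecture holds at a flat boundary with zero data for all $p\ge2$ and all $n$.

The proof compares $\sqrt{u_1(x)u_2(y)}$ with the $2$-solution evaluated at the point $(|x-y|/2,h)$, where $h$ is a mean of $x_n$ and $y_n$. We use the geometric mean in Section~\ref{sec:geom} and the arithmetic mean in Section~\ref{sec:arith}.

\section{The $2$-solution}

We write $q=p-1$, $\al=\al(p)$, $k=1+\al$ and $\delta=3\al-1>0$. Then \eqref{k} is equivalent to
\[
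q=\frac{k}{\al\delta}.
\]
The function $\al(p)$ decreases to $1/3$, and $\al(7/4)<6/5$, $\al(2)=1$, $\al(7)=1/2$. For $0<\omega<\pi/2$ put
\begin{gather*}
c=\cos\omega,\quad d=\sin\omega,\quad \sigma=\sin2\omega,\quad \eta=\cos2\omega,\quad \nu=(c,d),\quad\tau=(-d,c),\\
R_1=c^2+\al d^2,\quad R_2=d^2+\al c^2,\quad z=\frac{2\al\eta}{\sigma},\quad \Lambda=\delta+\frac{4\al\eta^2}{k\sigma^2}.
\end{gather*}
These quantities satisfy
\begin{equation}\label{char}
1+\frac{qz^2}{k^2}=\frac{q\al\Lambda}{k}.
\end{equation}
For $Z=(r,h)$ in the open quadrant define
\[
G(Z,\omega)=k\log(\nu\cdot Z)-\al\log\sigma,\qquad \varphi(Z)=\min_\omega G(Z,\omega).
\]

\begin{lem}\label{planar}
The minimizing $\omega$ is unique and is a smooth increasing function of $r/h$. If $Z$ is scaled so that $\nu\cdot Z=k$, then
\begin{gather}
\nabla\varphi=\nu,\qquad Z=k\nu+z\tau=(R_1/c,\,R_2/d),\label{pos}\\
\nabla^2\varphi[Y]=-\frac{(\nu\cdot Y)^2}{k}-\frac{J(Y)^2}{k^2\Lambda},\qquad J(Y)=hY_1-rY_2.\label{hess}
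\end{gather}
The first and second derivatives of $\varphi$ in the variables $\log r,\log h$ are bounded. The function $U=e^\varphi$ is $p$-harmonic, is homogeneous of degree $k$, and vanishes on the sides of the quadrant.
\end{lem}

\begin{proof}
Let $\nu\cdot Z=k$. Then $G_\omega=\tau\cdot Z-z$. If $Z$ and $\omega$ move with constant velocities $Y$ and $o$, then
\begin{equation}\label{G1}
\ddot G=-\frac{(\nu\cdot Y+o\,\tau\cdot Z)^2}{k}+2o\,\tau\cdot Y+\Bigl(\frac{4\al}{\sigma^2}-k\Bigr)o^2 .
\end{equation}
When $\tau\cdot Z=z$, this becomes
\begin{equation}\label{G2}
\ddot G=-\frac{(\nu\cdot Y)^2}{k}+2o\Bigl(\tau\cdot Y-\frac zk\,\nu\cdot Y\Bigr)+\Lambda o^2 .
\end{equation}
So every critical point in $\omega$ is a nondegenerate minimum. Since $G\to\infty$ at both ends, there is exactly one. This gives \eqref{pos}, and $r/h=dR_1/(cR_2)$ is injective in $\omega$, hence increases from $0$ to $\infty$. Minimizing \eqref{G2} in $o$ gives \eqref{hess}, because $k\tau-z\nu=(-h,r)$.

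The bounds follow from $r\varphi_r=R_1$, $h\varphi_h=R_2$ and $\inf\Lambda\sigma^2>0$. Since $R_i\ge\min(1,\al)$, the function $U$ vanishes on the sides. Finally, \eqref{char} says that $q\nabla^2\varphi[\nu]+\nabla^2\varphi[\tau]+q=0$, which is \eqref{main} for $e^\varphi$.
\end{proof}

By odd reflection \cite{Ma}, $U$ extends to the whole plane; this is the $2$-solution. The function $U(x_1,x_n)$ and its positive and negative parts are the extremals for all our results when $p\in\mathcal P$.

\section{Two-point barriers}

For a unit vector $e$ put $A(e)=I+(q-1)e\otimes e$. A \emph{coupling} of unit vectors $\nu_1,\nu_2$ is a pair of random vectors $\xi=(\xi_1,\xi_2)$ with $\E\,\xi_i\otimes\xi_i=A(\nu_i)$.

Write $x=(x',x_n)$, and let
\[
\mathcal D=\{(x,y)\in H\times H:\ x\ne y\},\qquad L=x_n+y_n+|x-y|.
\]
The symbols $\nabla_1,\nabla_2$ denote the gradients in $x$ and $y$. Let $\Sigma_2$ be the set of pairs with $|x'-y'|\le x_n$ and $2y_n\le x_n$. Let $\Sigma_1$ be the same set with $x$ and $y$ interchanged.

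\begin{defn}\label{barrier}
A continuous function $\Psi$ on $\mathcal D$ is a \emph{barrier of order} $\kappa>0$ if there is a constant $K$ with the following property. At each point of $\mathcal D$ there are lengths $0<\ell_1,\ell_2\le L$ and a $C^2$ function $\Psi^*$ touching $\Psi$ locally from above such that, with $V_i=2\nabla_i\Psi^*$ and $N=1/\ell_1+1/\ell_2$:
\begin{itemize}
\item[(i)] $-K\log(LN)\le\Psi-\kappa\log L\le K$;
\item[(ii)] $|V_i|\le K/\ell_i$ and $|\nabla_i\nabla_j\Psi^*|\le K/(\ell_i\ell_j)$;
\item[(iii)] $|V_1|+|V_2|\ge N/K$, and $|V_i|\ge1/(K\ell_i)$ outside $\Sigma_i$;
\item[(iv)] any unit vectors $\nu_i$ with $V_i=|V_i|\nu_i$ have a coupling $\xi$ for which
\[
\cE:=\E\,\nabla^2\Psi^*[\xi]+\frac q2\bigl(|V_1|^2+|V_2|^2\bigr)\le0 .
\]
\end{itemize}
\end{defn}

We call $u_1,u_2$ an \emph{admissible pair} in $B_R^+$ if they are nonnegative weak subsolutions of \eqref{main}, are continuous in the closed half-ball, vanish on its flat part, and satisfy $u_1u_2\equiv0$. Put $M_i(\rho)=\sup_{B_\rho^+}u_i$.

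\begin{prop}\label{max}
If a barrier of order $\kappa$ exists, then every admissible pair in $B_1^+$ satisfies
\[
M_1(\rho)M_2(\rho)\le C\rho^{2\kappa}M_1(1)M_2(1),\qquad 0<\rho<1,
\]
where $C=C(n,p,\kappa,K)$.
\end{prop}

\begin{proof}
We use the equation in the following form (cf.\ \cite{JLM}). If $(P,X)$ belongs to the closed second order superjet of $\log u_i$ at a point where $u_i>0$, then
\begin{equation}\label{visc}
\operatorname{tr}(A(e)X)+q|P|^2\ge0\quad\text{for some unit $e$ with }P=|P|e.
\end{equation}
This condition is closed, so it suffices to consider the superjet itself. If the condition failed, a quadratic polynomial which is a weak supersolution near the point would touch $u_i$ strictly from above. This contradicts the comparison principle.

In the variables $(x'-y',x_n,y_n)$, the closures of $\Sigma_1$ and $\Sigma_2$ are cones meeting only at the origin. Choose functions $S>0$ and $0\le\vartheta\le1$ of these variables, smooth off the origin and homogeneous of degrees $1$ and $0$, such that
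\[
S=x_n,\ \vartheta=1\ \text{ near }\Sigma_2,\qquad S=y_n,\ \vartheta=0\ \text{ near }\Sigma_1 .
\]
Then $S$ is comparable to $L$, so $SN$ is bounded below. Put
\[
\varrho=1-|\vartheta x+(1-\vartheta)y|^2-S^2,\qquad \ep=S^\beta/2,
\]
where $\beta\in(0,1/2)$ will be fixed below. On the bounded set $\{\varrho>0\}$ define
\[
\Theta=(1-\ep)\Psi+\kappa\ep\bigl(\log S-1/\beta\bigr)-2(K+\kappa)\log\varrho .
\]

After rescaling, we may assume that the pair is admissible in a fixed large half-ball, whose spherical boundary is away from $\{\varrho\ge0\}$, and that $u_i\le1$. We claim that
\[
F=\tfrac12\log\bigl(u_1(x)u_2(y)\bigr)-\Theta\le C .
\]
This proves the proposition, since by (i) we have $\Theta\le\kappa\log L+C$ near the origin. It suffices to prove the claim for the pair $(u_i-\epsilon_0)_+$, uniformly in $\epsilon_0>0$. Its supports are at a positive distance from each other and from $\partial H$. Hence $F$ attains an interior maximum, unless $F\equiv-\infty$.

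Let $\ep_*$ be the value of $\ep$ at the maximum point. Replace $\Psi$ by $\Psi^*$ in $\Theta$, and write the result as $\Theta^*=(1-\ep_*)\Psi^*+\chi$. Then
\[
\nabla\chi=(\ep_*-\ep)\nabla\Psi^*-(\Psi^*-\kappa\log S)\nabla\ep-2(K+\kappa)\nabla\log\varrho .
\]
By (i), $|\Psi-\kappa\log S|\le CSN$. Therefore, at the maximum point,
\begin{equation}\label{chi}
|\nabla\chi|\le C(\beta\ep_*N+\varrho^{-1}),\qquad
|\nabla^2\chi|\le C(\beta\ep_*N^2+N\varrho^{-1}+\varrho^{-2}),
\end{equation}
with $C$ independent of $\beta$. Moreover, $\nabla_i\chi=0$ if the point lies in $\Sigma_i$.

Put $P_i=2\nabla_i\Theta^*$. The theorem on sums \cite[Theorem 3.2]{CIL} and \eqref{visc} give unit vectors $e_i$ with $P_i=|P_i|e_i$ such that
\begin{equation}\label{sums}
0\le\E\,\nabla^2\Theta^*[\tilde\xi]+\frac q2\bigl(|P_1|^2+|P_2|^2\bigr)
\end{equation}
for every coupling $\tilde\xi$ of $e_1,e_2$. If the point lies in $\Sigma_i$, take $\nu_i=e_i$. Otherwise take $\nu_i=V_i/|V_i|$; then (iii) gives $|e_i-\nu_i|\le C\ell_i|\nabla\chi|$.

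Let $\xi$ be the coupling from (iv). Obtain $\tilde\xi_i$ from $\xi_i$ by the plane rotation taking $\nu_i$ to $e_i$. By (ii), this changes $\E\,\nabla^2\Psi^*$ by at most $CN|\nabla\chi|$. Thus \eqref{sums} and (iv) imply
\[
\frac q2\,\ep_*(1-\ep_*)\bigl(|V_1|^2+|V_2|^2\bigr)\le C\bigl(N|\nabla\chi|+|\nabla\chi|^2+|\nabla^2\chi|\bigr).
\]
For small $\beta$, (iii) and \eqref{chi} now give $\ep_*N\le C/\varrho$. Since $\ep_*\ge N^{-\beta}/C$, we obtain $N\le C\varrho^{-2}$. By (i), at the maximum point,
\[
F\le-\Theta\le(K+\kappa)\log N+2(K+\kappa)\log\varrho+C\le C.\qedhere
\]
\end{proof}

Our barriers will be symmetric functions of $x_n$ and $y_n$ which otherwise depend only on $|x-y|$. For them, (iv) is a planar computation, and we now fix its notation. Let $x_+$ be the higher and $x_-$ the lower point, with heights $h_\pm$. Write
\[
x_+-x_-=2re,\qquad e=te'+se_n,\qquad e^\perp=-se'+te_n,
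\]
where $e'$ is a horizontal unit vector, $e_n$ is the vertical one, $0\le s\le1$ and $t=\sqrt{1-s^2}$. We use the frame $(e,e^\perp)$ at $x_+$ and the mirror frame $(-e,e^\perp)$ at $x_-$.

The gradients $V_\pm$ lie in the plane of these frames. We always give $\xi_+$ and $\xi_-$ the same independent standard Gaussian component orthogonal to this plane. It is a horizontal translation of the pair and contributes nothing. Let $\xi_\pm=(a_\pm,b_\pm)$ denote the planar components. For any quantity $f_\pm$ put
\[
\bar f=(f_++f_-)/2,\qquad \hat f=(f_+-f_-)/2 .
\]
When $x_\pm$ move with constant velocities $\xi_\pm$, we have
\begin{equation}\label{kin}
\dot r=\bar a,\quad \ddot r=\frac{\hat b^2}{r},\quad \dot h_\pm=tb_\pm\pm sa_\pm,\quad
\dot s=\frac{t\hat b}{r},\quad \ddot s=-\frac{2t\bar a\hat b+s\hat b^2}{r^2}.
\end{equation}

\section{The geometric mean}\label{sec:geom}

In this section $h=\sqrt{h_+h_-}$ and $\Psi=\Psi^*=\varphi(r,h)$. By scaling we assume \eqref{pos}. In the frames above we use the coupling
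\begin{equation}\label{coup}
\xi_\pm=A(\nu_\pm)^{1/2}g,
\end{equation}
where $g$ is a standard planar Gaussian vector. Put $v=d^2$ and
\begin{gather*}
P=(q-1)\delta=\frac1\al+2-3\al,\qquad \theta=\frac{\sqrt q-1}{\sqrt q+1},\\
D=k\Lambda c^2d^2,\qquad \mu=1-\frac{D}{R_1R_2}.
\end{gather*}
Direct substitution gives
\begin{equation}\label{ids}
\begin{gathered}
D=\al(1-Pc^2d^2),\qquad R_1R_2=\al+(1-\al)^2c^2d^2,\qquad c^2d^2|Z|^2=\al k-D,\\
\mu=\frac{2k(1-\al)c^2d^2}{R_1R_2},\qquad d(\eta h-\sigma r)=\al-(1+3\al)v .
\end{gathered}
\end{equation}
The next identity reduces all inclinations of the pair to two coefficients which do not depend on $s$.

\begin{lem}\label{identity}
Let $w=sr/h$ and $V_-\ne0$. Then
\[
h^2|V_+|^2|V_-|^2\,\cE=s^2\bigl(t^2E_1+(\eta s-\sigma w)^2E_2\bigr),
\]
where
\[
E_1=\frac{2q\al^2}{R_2}(PB-R_1),\qquad
E_2=-\frac{2q\al^2R_1}{R_2}-\frac{q-1}{\Lambda}\bigl(h^2+(2-\mu)r^2\bigr),
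\]
and
\begin{multline*}
B=v(1-2v)+\frac{\theta k\,v(1-v)}{R_1}\\
+\frac{1-v}{2R_1D}\Bigl[2\theta k^2(1-\al)v^2-\frac{R_1R_2}{\al}\bigl(\al-(1+3\al)v\bigr)^2\Bigr].
\end{multline*}
\end{lem}

\begin{proof}
Let $\lambda_\pm=h/h_\pm$. Then $\lambda_+\lambda_-=1$, $\hat\lambda=-w$ and $\overline{\lambda^2}=1+2w^2$. Put $Y_\pm=(a_\pm,\lambda_\pm\dot h_\pm)$. We have $\dot Z=\bar Y$ and $\ddot h=-\hat Y_2^2/h$, and
\begin{equation}\label{V}
V_\pm=(c\pm sd\lambda_\pm,\ td\lambda_\pm),\qquad V_\pm\cdot\xi_\pm=\nu\cdot Y_\pm .
\end{equation}
Since $cr+dh=k$, every vector $Y$ satisfies
\[
\frac{(\nu\cdot Y)^2}{k}=\frac{cY_1^2}{r}+\frac{dY_2^2}{h}-\frac{cd}{krh}J(Y)^2 .
\]
We apply this to $\hat Y$ and use $\bar f^2=\overline{f^2}-\hat f^2$. Then \eqref{hess} and \eqref{kin} give
\begin{equation}\label{second}
\ddot\Psi=-\frac{\overline{(\nu\cdot Y)^2}}{k}-\frac{\overline{J(Y)^2}}{k^2\Lambda}+\frac cr|\hat\xi|^2+\frac{\mu J(\hat Y)^2}{k^2\Lambda}.
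\end{equation}

Next, $J(Y_\pm)=\lambda_\pm\,m\cdot\xi_\pm$ with $m=\bigl((h_++h_-)/2,\,-rt\bigr)$. This vector satisfies $|m|=|Z|$ and $m\wedge V_\pm=kt$. Therefore
\begin{gather*}
\E(m\cdot\xi_\pm)^2=q|Z|^2-(q-1)\frac{k^2t^2}{|V_\pm|^2},\\
J(\hat Y)^2=(m\cdot\hat\xi)^2+\tfrac12\,\overline{(\lambda^2-1)(m\cdot\xi)^2}.
\end{gather*}
From \eqref{V} we find $V_+\wedge V_-=2kdst/h$ and
\[
\overline{|V|^2}=1+2d^2w^2-\sigma sw,\qquad |V_+|^2|V_-|^2=t^2+(\eta s-\sigma w)^2 .
\]
With $X=t^2/(|V_+|^2|V_-|^2)$, it follows that
\[
\overline{t^2/|V|^2}=X(1+2d^2w^2-\sigma sw),\qquad
\overline{t^2\lambda^2/|V|^2}=X(1+2c^2w^2+\sigma sw).
\]
The square of the matrix $\nu_+\otimes\nu_+-\nu_-\otimes\nu_-$ is $(\nu_+\wedge\nu_-)^2I$. Hence \eqref{coup} gives
\[
\E\,\hat\xi\otimes\hat\xi=X(\sqrt q-1)^2\frac{k^2d^2s^2}{h^2}\,I .
\]
Also $\E(\nu\cdot Y_\pm)^2=q|V_\pm|^2$, and \eqref{char} can be written as
\begin{equation}\label{char2}
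\frac{q|Z|^2}{k^2\Lambda}=\frac{q\al}{k}+\frac{q-1}{\Lambda}.
\end{equation}
Substituting all this in \eqref{second}, we arrive at
\begin{align*}
\cE={}&-\frac{q\al}{k}(2c^2w^2+\sigma sw-\mu w^2)+X\,\frac{q-1}{\Lambda}(1-\mu)(\sigma sw-2d^2w^2)\\
&+X\Bigl(\frac{2c}{r}+\frac{\mu|Z|^2}{k^2\Lambda}\Bigr)(\sqrt q-1)^2\frac{k^2d^2s^2}{h^2}
-(1-X)\frac{q-1}{\Lambda}\bigl(1+(2-\mu)w^2\bigr).
\end{align*}
By \eqref{pos} and \eqref{ids}, the first three terms are $s^2/h^2$ times, respectively,
\[
-\frac{2q\al^2R_1}{R_2},\qquad X\,\frac{2q\al^2}{R_2}P\eta v,\qquad
X\,\frac{2q\al^2}{R_2}P\,\frac{\theta k\,v(1-v)}{R_1}\Bigl(1+\frac{k(1-\al)v}{D}\Bigr).
\]
In the last term write $1+(2-\mu)w^2=t^2+s^2\bigl(h^2+(2-\mu)r^2\bigr)/h^2$. The part with $t^2$ contributes to $E_1$ the quantity
\[
-\frac{(q-1)(\eta h-\sigma r)^2}{\Lambda}=-\frac{(q-1)k(1-v)\bigl(\al-(1+3\al)v\bigr)^2}{D},
\]
and the rest contributes to $E_2$. The lemma follows.
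\end{proof}

\begin{lem}\label{signs}
If $7/4\le p\le7$, then $E_1\le0$ and $E_2\le0$.
\end{lem}

\begin{proof}
Let first $2\le p\le7$, so that $1/2\le\al\le1$. Then $E_2<0$, because $\mu<1$. Further, $0\le P\le5/2$ and $R_1\ge1-v/2$. The product $\theta k$ decreases in $\al$, since
\[
\frac{d\log\theta}{d\al}\le-\frac{3}{\delta\sqrt q}=-3\sqrt{\frac{\al}{k\delta}}<-1 .
\]
Hence $\theta k\le\frac3{10}(7-2\sqrt6)<0.631$ and $2\theta k^2(1-\al)<1$. As $R_1R_2\ge\al$, the square bracket in $B$ is at most
\[
v^2-\bigl(\al-(1+3\al)v\bigr)^2=\al(1-3v)\bigl(2v-\al(1-3v)\bigr)\le\frac\al2(1-3v)(7v-1).
\]
We use two elementary inequalities:
\[
\frac{v(1-v)}{1-v/2}\le\frac{2+34v}{49},\qquad
\frac{1-v}{(1-v/2)\bigl(4-10v(1-v)\bigr)}\le\frac9{20}\quad\Bigl(v\le\frac13\Bigr).
\]
The first compares a concave function with its tangent at $1/4$. The second is equivalent to $(1-3v)(16-40v+15v^2)\ge0$. They yield
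\[
B\le0.026+1.438v-2v^2+0.45\,[(1-3v)(7v-1)]_+ .
\]
The polynomials $2v^2-1.638v+0.374$ and $11.45v^2-6.138v+0.824$ have negative discriminants. Thus $B\le\frac25(1-v/2)$, and $PB\le R_1$.

Let now $7/4\le p<2$. Then $1<\al<6/5$, the numbers $P,\theta,\mu$ are negative, and
\[
|P|\le\frac{23}{30},\qquad |\theta|k\le\frac14,\qquad 1\le R_i\le\al\le D .
\]
Consequently
\[
-B\le v(2v-1)+\tfrac14v(1-v)+\tfrac35(1-v)\bigl((3+1/\al)v-1\bigr)^2 .
\]
For $v\le1/2$ the last square is at most $1$, and $-B<1$. For $v\ge1/2$ it is at most $(4v-1)^2\le16v-7$, and
\[
-B\le1+(1-v)(8v-5.2)<5/4 .
\]
In both cases $PB<1\le R_1$.

Finally, by \eqref{ids} and \eqref{char2},
\[
E_2=-2q\al R_1+\frac{1-q}{\Lambda}(h^2+2r^2)+\mu r^2\frac{q|Z|^2}{k^2\Lambda}.
\]
Here $|Z|^2/\Lambda=k(\al k/D-1)\le k\al$. So $E_2\le-2q\al(1-\al|P|)<0$.
\end{proof}

\begin{prop}\label{geom}
For $7/4\le p\le7$, the function $\varphi\bigl(|x-y|/2,\sqrt{x_ny_n}\bigr)$ is a barrier of order $k(p)$.
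\end{prop}

\begin{proof}
Take $\ell_\pm=\min(r,h_\pm)$. Conditions (i) and (ii) follow from Lemma~\ref{planar}. As vectors of $\R^n$,
\[
V_\pm=\pm\frac{R_1}{r}\,e+\frac{R_2}{h_\pm}\,e_n .
\]
Thus $\ell_+|V_+|$ is bounded below. If $\ell_-|V_-|\to0$ along a sequence of pairs, then $s\to1$ and $r/h_--R_1/R_2\to0$. In particular $r,h_+,h_-$ are comparable. Then $\omega$ stays away from the endpoints, and $\liminf R_1/R_2>1/2$. Hence eventually $h_+=h_-+2sr>2h_-$ and $2rt\le h_+$, so the pair lies in the exceptional set of its lower point. This proves (iii).

If $V_-\ne0$, condition (iv) follows from Lemmas~\ref{identity} and~\ref{signs}. Let $V_-=0$, so that $s=1$ and $c=d\lambda_-$. Given any $\nu_-$, choose $e'$ so that $\nu_-$ lies in the plane of the frames and has nonnegative second component. For $s=1$, the ratio $c/(d\lambda_-)$ strictly decreases in $\omega$. By \eqref{V} and the intermediate value theorem, $\nu_-$ is therefore a limit of the directions of $V_-$ at nearby pairs with $s<1$. The coupling \eqref{coup} is continuous in $\nu_\pm$, so $\cE\le0$ in the limit.
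\end{proof}

\section{The arithmetic mean}\label{sec:arith}

Now let $p\ge7$ and $h=(h_++h_-)/2$. By \eqref{kin},
\[
Y=\dot Z=(\bar a,\ t\bar b+s\hat a).
\]
We use the coupling
\begin{equation}\label{coup2}
\xi_\pm=\sqrt q\,g_1\nu_\pm+g_2\nu_\pm^\perp,
\end{equation}
where $g_1,g_2$ are independent standard Gaussian variables and $\perp$ is the rotation by $\pi/2$ in each frame. We call the motions with velocities $\nu_\pm$ and $\nu_\pm^\perp$ \emph{normal} and \emph{tangential}. They enter $\cE$ with the weights $q$ and $1$.

It is convenient to build $\al,k,\Lambda,G,\varphi$ from a parameter $q'\ge q$ in place of $q$. Note that $1/3<\al\le1/2$ and $\Lambda\ge\delta+\eta^2/\sigma^2$.

Consider first $\varphi(r,h)$, normalized by \eqref{pos}. Define $\chi\in[0,\pi/4]$ and $\Pi$ by
\[
\sin2\chi=s\sigma,\qquad \Pi=\cos2\chi=\sqrt{t^2+s^2\eta^2}.
\]
Then $\max(t,|\eta|)\le\Pi\le\cos^2\chi$ and $s^2\sigma^2/4\le\sin^2\chi\le s^2/2$. The gradients are
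\[
V_\pm=(c\pm sd,\ td),\qquad |V_\pm|=\cos\chi\pm\sin\chi,
\]
so $\overline{|V|^2}=1$. Assume $\Pi>0$. For the normal and the tangential motion, respectively, we find
\begin{equation}\label{motions}
\begin{aligned}
\nu\cdot Y&=\cos\chi,&\quad \tau\cdot Y&=-\frac{s\eta\sin\chi}{\Pi},&\quad \hat b&=-\frac{td\sin\chi}{\Pi};\\
\nu\cdot Y&=0,& \tau\cdot Y&=\frac{t\cos\chi}{\Pi},& \hat b&=\frac{(\Pi-\eta)\sin\chi}{2c\,\Pi}.
\end{aligned}
\end{equation}
Let $Q_1(o)$ and $Q_2(o)$ be the corresponding second derivatives of $G$ when $\dot\omega=o$. Each is the right-hand side of \eqref{G2} plus $c\ddot r=c^2\hat b^2/R_1$. They are functions of $\omega$, $s$ and $o$ only.

\begin{lem}\label{Q}
Let $o_1=z\cos\chi/(k\Lambda)$. For every $o$,
\begin{align*}
Q_1(o_1+o)+1&\le\frac{1+7\sin^2\chi}{q'\Lambda}-\frac7{12}\sin^2\chi-2o\,\frac{s\eta\sin\chi}{\Pi}+\Lambda o^2,\\
Q_2(o)&\le3\sin^2\chi+2o\,\frac{t\cos\chi}{\Pi}+\Lambda o^2 .
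\end{align*}
\end{lem}

\begin{proof}
The second inequality follows from $|c\hat b|\le\sin\chi$ and $R_1\ge1/3$. For the first, \eqref{char} gives
\[
Q_1(o_1)+1=\sin^2\chi+\frac{\cos^2\chi}{q'\Lambda}-2\Bigl(1-\frac\delta\Lambda\Bigr)\frac{\sin^2\chi\cos^2\chi}{\Pi}+\frac{c^2d^2}{R_1}\,\frac{t^2\sin^2\chi}{\Pi^2}.
\]
Now use $\delta\le4/q'$ and $c^2d^2/R_1\le(1+1/\sqrt3)^{-2}<5/12$. The dependence on $o$ is read from \eqref{G2}.
\end{proof}

\begin{prop}\label{all}
Let $p\ge7$ and $q'=72q$. Then $\varphi(r,h)$ is a barrier of order $k(72p-71)>4/3$.
\end{prop}

\begin{proof}
Take $\ell_\pm=\min(r,h)$. Conditions (i) and (ii) follow from Lemma~\ref{planar}. In our normalization, $\ell_\pm$ are comparable to $1$ and $|V_+|\ge1$. The vector $V_-$ is small only if $s$ is close to $1$ and $r/h$ is close to $1$, and then $h_-/h_+$ is small. This proves (iii). Also $\Pi>0$, since $h_->0$.

Minimize both bounds of Lemma~\ref{Q} in $o$. Since $q\ge6$, we get
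\[
\Lambda\cE\le\frac1{16}-\frac\Lambda2\sin^2\chi-\frac{s^2\eta^2\sin^2\chi+t^2\cos^2\chi}{\Pi^2}.
\]
If $s^2\le1/2$, the last fraction is at least $1/2$. Otherwise it is at least $\sin^2\chi\ge\sigma^2/8$, while $\frac\Lambda2\sin^2\chi\ge\eta^2/16$. In both cases $\cE\le0$.
\end{proof}

For $q'=q$, the term $-\frac7{12}\sin^2\chi$ dominates except near the diagonal $\omega=\pi/4$, where $\Lambda$ is small. There we gain by making $G$ more concave in $\omega$.

\begin{prop}\label{large}
There are absolute constants $\ep>0$ and $p_0$ such that, for $p\ge p_0$ and $q'=q$, the function
\[
\Psi=\min_\omega G_\ep,\qquad G_\ep=G\bigl((r,h),\omega\bigr)+\ep s^2\sin^22\omega,
\]
is a barrier of order $k(p)$.
\end{prop}

\begin{proof}
In this proof $C$ and the constants in $O(\cdot)$ are absolute. Let $\ep$ be small and $q\ge8/\ep$. Then $\delta\le\ep/2$. Fix a pair and a minimizing $\omega$, and scale so that $\nu\cdot Z=k$. The equation $\partial_\omega G_\ep=0$ gives
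\begin{equation}\label{shift}
\tau\cdot Z=z-4\ep s^2\sigma\eta,\qquad cr=R_1+2\ep s^2\sigma^2\eta .
\end{equation}
Thus $cr$ and $dh=k-cr$ lie in $[1/4,2]$, and $\ell_\pm=\min(r,h)$ is comparable to $1$. The inequality $\partial_\omega^2G_\ep\ge0$ gives, by \eqref{G1},
\[
0\le\delta+C\eta^2/\sigma^2-8\ep s^2 .
\]
Consequently $\Pi^2\ge\ep/C$.

Let $o_1$ be as in Lemma~\ref{Q}, and let $o_2=-1/\Lambda$. Then
\begin{equation}\label{o}
|o_i|\le\frac{\sigma}{\eta^2},\qquad |o_i|\le\frac\sigma\delta,\qquad
qo_1^2+o_2^2\ge\frac{q\al}{2k\Lambda}\ge\frac{q}{8\Lambda},
\end{equation}
where the last estimate uses \eqref{char}. We obtain $\Psi^*$ from $G_\ep$ by replacing $\omega$ with an affine function of $(x,y)$ which has the minimizing value at the given pair. For any such function,
\[
V_\pm=\bigl(c\pm sd,\ t(d\pm j)\bigr),\qquad j=2\ep s\sigma^2/r=O(\ep s\sigma^2).
\]
The unperturbed vectors have length at least $\Pi/\sqrt2\ge t/\sqrt2$. So the relative perturbation is $O(j)$, and $|V_\pm|\ge\Pi/2$. This proves (iii).

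The velocities of the normal and tangential motions are orthogonal in $\R^{2n}$. Choose the gradient of the affine function in their span, so that $\dot\omega=o_1$ for the first motion and $\dot\omega=o_2$ for the second. Each derivative of $G_\ep$ in $\omega$ costs at most a factor $C/\sigma$, so (ii) follows from $|o_i|\le\sigma/\delta$. Condition (i) holds because $\varphi\le\Psi\le\varphi+\ep$.

It remains to check (iv). For both motions, $Y$ and $\hat b^2$ differ from the values \eqref{motions} by $O(\ep s^2\sigma^2)$, and $\hat b=O(s)$. For $s\ge1/2$ this follows from the bound on the relative perturbation. For $s\le1/2$ these quantities are uniformly smooth in $(s,j)$. Under $(s,j)\mapsto(-s,-j)$ the vector $Y$ is even and $\hat b$ is odd, so the changes are $O(j(s+j))$, as claimed. Also $\overline{|V|^2}=1+t^2j^2$.

By \eqref{kin}, $\dot s$ and $\ddot s$ are $O(s)$. Hence the second derivative of $s^2\sigma^2$ along the $i$-th motion is
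\[
s^2\bigl[(16\eta^2-8)o_i^2+O(\sigma|o_i|+\sigma^2)\bigr].
\]
Together with \eqref{G1} and \eqref{shift}, this gives
\[
\ddot\Psi^*\le Q_i(o_i)+\ep s^2\bigl[(C\eta^2-7)o_i^2+C\sigma^2\bigr].
\]
If $C\eta^2\ge1$, then $o_i=O(\sigma)$ by \eqref{o}. So the bracket is always at most $-6o_i^2+O(\sigma^2)$.

On the other hand, $t\cos\chi/\Pi\ge t\ge1-s^2$. For $q\ge36$, Lemma~\ref{Q} therefore gives
\[
q\bigl(Q_1(o_1)+1\bigr)+Q_2(o_2)\le\frac{2s^2+7\sin^2\chi}{\Lambda}-\frac q2\sin^2\chi\le\frac{6s^2}{\Lambda}-\frac{qs^2\sigma^2}{8}.
\]
Using the last estimate in \eqref{o}, we conclude that
\[
\cE\le s^2\Bigl[\frac{6-3\ep q/4}{\Lambda}+q\sigma^2\Bigl(C\ep-\frac18\Bigr)\Bigr].
\]
Fix $\ep$ with $C\ep\le1/8$ and put $p_0=1+8/\ep$. Then $\cE\le0$.
\end{proof}

\section{Growth and boundary regularity}

Put $\kappa=k(p)$ for $p\in\mathcal P$, and $\kappa=k(72p-71)$ for $7<p<p_0$. In all cases $\kappa>4/3$. Below, $n\ge2$, $p\ge7/4$, and $C$ depends only on $n$ and $p$.

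\begin{thm}\label{twophase}
Every admissible pair in $B_1^+$ satisfies
\[
M_1(\rho)M_2(\rho)\le C\rho^{2\kappa}M_1(1)M_2(1),\qquad0<\rho<1 .
\]
For $p\in\mathcal P$ the exponent is optimal.
\end{thm}

\begin{proof}
Apply Proposition~\ref{max} to the barriers of Propositions~\ref{geom}, \ref{all} and~\ref{large}. The positive and negative parts of $U(x_1,x_n)$ show optimality.
\end{proof}

In particular, we obtain a Friedland--Hayman inequality on the hemisphere.

\begin{cor}
Let $p\in\mathcal P$. Suppose that two disjoint open cones in $H$ carry positive $p$-harmonic functions which vanish continuously on their boundaries and are homogeneous of degrees $k_1,k_2>0$. Then $k_1+k_2\ge2k(p)$. Equality holds for two complementary right-angled wedges.
\end{cor}

Let now $u$ be $p$-harmonic in $B_1^+$, continuous in the closure and zero on the flat part. Its odd extension is $p$-harmonic \cite{Ma}, so the interior gradient H\"older estimates \cite{Le} hold up to $\partial H$. Put $\lambda=\partial_nu(0)$.

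\begin{lem}\label{hopf}
We have $\sup_{B_{1/2}^+}u^+\le C\bigl(\sup_{B_1^+}u^-+|\lambda|\bigr)$.
\end{lem}

\begin{proof}
Otherwise there are solutions $u_j$ with $\sup_{B_{1/2}^+}u_j=1$, $u_j\ge-1/j$ and $\partial_nu_j(0)\to0$. Harnack's inequality for $u_j+1/j$, applied along chains of balls starting at $e_n/2$, gives $|u_j|\le Cx_n^{-b}$ in $B_{7/8}^+$ for some $b=b(n,p)>0$. The local maximum estimate \cite[Chapter 3]{HKM} with exponent $1/(2b)$ then bounds the odd extensions in $B_{3/4}$. A subsequence converges in $C^1_{\rm loc}(B_{3/4})$ to a nontrivial solution which is nonnegative in $B_{3/4}^+$ and has zero normal derivative at the origin. This contradicts Hopf's lemma \cite{Va}.
\end{proof}

\begin{thm}\label{regularity}
Let $|u|\le1$. For $x\in B_1^+$,
\[
|u(x)|\le C\bigl(|\lambda||x|+|x|^\kappa\bigr),\qquad |u(x)-\lambda x_n|\le C|x|^{\min(\kappa,2)} .
\]
For $p\ge2$, the normal derivative is bounded in $C^{0,\kappa-1}(B_{1/2}\cap\partial H)$.
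\end{thm}

\begin{proof}
By Theorem~\ref{twophase}, one of $u^+$ and $u^-$ is at most $C\rho^\kappa$ in $B_\rho^+$. The rescaled Lemma~\ref{hopf} bounds the other in $B_{\rho/2}^+$ by $C(\rho^\kappa+|\lambda|\rho)$. This is the first inequality.

For the second, assume $\lambda\ne0$ and let $\rho_0=\min(|\lambda|^{1/(\kappa-1)},1/2)$. Since $|\lambda|\le C$, the numbers $|\lambda|$ and $\rho_0^{\kappa-1}$ are comparable. For $|x|\ge\rho_0$, the second inequality follows from the first. The function $\rho_0^{-\kappa}u(\rho_0x)$ is bounded in $B_1$, and its gradient at the origin has length comparable to $1$. By the gradient H\"older estimate, the equation is uniformly elliptic in a ball of fixed radius, and there Schauder estimates bound the second derivatives. Thus, for $|x|\le\rho_0$,
\[
|u(x)-\lambda x_n|\le C\rho_0^{\kappa-2}|x|^2\le C|x|^{\min(\kappa,2)} .
\]
The last assertion follows by comparing the expansions at two nearby boundary points $x,y$, evaluated at $x+|x-y|e_n$.
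\end{proof}

\begin{thm}\label{liouville}
Let $u$ be $p$-harmonic in $H$ and vanish continuously on $\partial H$. If
\[
\liminf_{R\to\infty}R^{-\kappa}\sup_{B_R^+}|u|=0,
\]
then $u=\lambda x_n$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{twophase} to $u^+$ and $u^-$ in $B_R^+$, and let $R\to\infty$ along a suitable sequence. We find $u^+(x)u^-(y)=0$ for all $x,y$, so $u$ does not change sign. By Lemma~\ref{hopf}, $|u(x)|\le C|\lambda||x|$. The gradient H\"older estimate in large balls now shows that $\nabla u$ is constant.
\end{proof}

\section{Concluding remarks}

The doubling of variables used in Proposition~\ref{max} goes back to Ishii and Lions \cite{IL}, and the mirror coupling to Lindvall and Rogers \cite{LR}. Lee and Oh \cite{LO} optimize such couplings for a two-point function of the gradient. No novelty is claimed for this general scheme, or for applying it to a product. What is new here is the construction of barriers which attain the quasiradial exponent.

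Two questions are left open. The first is the sharp boundary exponent for $p\notin\mathcal P$. The coefficient $E_1$ takes positive values when $p$ is large, so the computation of Section~\ref{sec:geom} cannot cover all $p$, and we have not estimated $p_0$. The second is the interior problem for $p>2$. Theorem~\ref{regularity} settles it, for $p\in\mathcal P$, only at the points of a hyperplane with respect to which the solution is odd.

\end{document}
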